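\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{conj}[prop]{Conjecture}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
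\newcommand{\eps}{\varepsilon}
\newcommand{\bmat}[4]{\begin{bmatrix}#1&#2\\#3&#4\end{bmatrix}}

\begin{document}

\title[Failure of spectral rigidity]{Nonarithmetic Hecke triangle groups, and the failure of spectral rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Random matrix theory predicts that the number variance of the Laplace eigenvalues of a nonarithmetic hyperbolic surface grows only logarithmically. We disprove this prediction for the odd Maass cusp forms and for the even spectrum of the nonarithmetic Hecke triangle groups $\Gamma_q$, $q\in\{5,7,8,9,10,12,18\}$, and for certain closed nonarithmetic surfaces. The number variance and the remainder in the Weyl law grow at least like powers of the energy, with exponents given by the Lyapunov exponents of the Galois conjugate groups. For $\Gamma_5$ the remainder has mean size at least $T^{1/4-\eps}$, and we evaluate asymptotically an explicit oscillation of the odd spectrum that causes this.
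\end{abstract}

\maketitle

\section{Introduction and statement of main results}

We study the spectra of the Hecke triangle groups
\[
 \Gamma_q=\left\langle \bmat{0}{1}{-1}{0},\ \bmat{1}{\lambda}{0}{1}\right\rangle\leq\PSL_2(\R),\qquad \lambda=2\cos\frac\pi q,\quad q\geq3 .
\]
Building on \cite{MP}, Pohl \cite{Po} identified the parameters of the odd Maass cusp forms and of the even spectrum of $\Gamma_q$ with the zeros of two Fredholm determinants attached to the billiard flow in a hyperbolic triangle. This article is about the distribution of these zeros.

For $q\notin\{3,4,6\}$ the group $\Gamma_q$ is nonarithmetic, and two things are expected. There should be no even cusp forms, as conjectured by Phillips and Sarnak \cite{PS}, and the odd eigenvalues should be distributed like the eigenvalues of large random symmetric matrices (GOE). We do not settle the first expectation. We show that the second one, in its long-range form, is false for seven values of $q$.

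We write eigenvalues as $\frac14+t_j^2$. Let $N(t)$ count the $t_j$ in $(0,t]$, with the usual contribution of the scattering determinant if there is continuous spectrum, and let $R(t)$ be the remainder in the Weyl law for $N$ (see Section~\ref{prelims}). Then
\[
 R_\delta(t)=R(t+\delta)-R(t)
\]
is the deviation of the number of levels in $(t,t+\delta]$ from its expected value, which is of order $\delta t$. The \textit{number variance} is
\[
 V(T,\delta)=\frac1T\int_T^{2T}R_\delta(t)^2\,dt .
\]
The following is known.
\begin{itemize}
\item For every closed hyperbolic surface, $R(t)=\Omega\big((\log t/\log\log t)^{1/2}\big)$ \cite{He,Ra}. See \cite{JPT} for variable curvature.
\item For closed arithmetic surfaces the lengths of closed geodesics have exponentially large multiplicities. Selberg deduced that $R(t)=\Omega(t^{1/2}/\log t)$ (see \cite{He}), and Luo and Sarnak \cite{LS} obtained lower bounds for the number variance that are consistent with Poisson statistics.
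\item Bogomolny and Schmit \cite{BS} discovered exponential multiplicities for several nonarithmetic Hecke triangle groups, and related them to the growth of Galois conjugate traces. Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT} proved exponential growth of the mean multiplicity for semi-arithmetic groups of arithmetic dimension two with a modular embedding. See \cite{Zu} for higher arithmetic dimension. These results concern lengths. The eigenvalues of such groups are still expected to follow random matrix theory \cite{BGGS,BS,Zu}.
\end{itemize}

For generic chaotic systems Berry \cite{Be} predicted the GOE variance, which is asymptotic to $2\pi^{-2}\log(\delta T)$ when $1/T\ll\delta\ll1$. A smoothed version holds on average over surfaces of large genus \cite{Ru}. Among hyperbolic surfaces the known exceptions are arithmetic. If arithmeticity were the only obstruction, then the following weak form of the prediction would hold.

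\begin{conj}\label{conj}
For a nonarithmetic lattice, and for the odd spectrum of a nonarithmetic Hecke triangle group, we have $V(T,\delta)\ll\log T$ for $1/T\leq\delta\leq1/\log T$.
\end{conj}

We disprove both parts. Put
\[
 \Lambda_q=\sum_{\substack{1<j<q/2\\ \gcd(j,q)=1}}\frac{q-2j}{q-2},\qquad \theta(\Lambda)=\frac{1-\Lambda}{2(1+\Lambda)},
\]
and let $\theta_q=\theta(\Lambda_q)$ for odd $q$ and $\theta_q=\frac12\theta(\Lambda_q)$ for even $q$. We have
\[
\begin{array}{c|ccccccc}
 q&5&7&8&9&10&12&18\\ \hline
 \Lambda_q&1/3&4/5&1/3&6/7&1/2&1/5&3/4\\
 \theta_q&1/4&1/18&1/8&1/26&1/12&1/6&1/28
\end{array}
\]

\begin{thm}\label{main}
Let $q\in\{5,7,8,9,10,12,18\}$ and $\eps>0$. Both for the odd Maass cusp forms and for the even spectrum of $\Gamma_q$ we have
\[
 V(T,\delta)\gg\delta^2\,T^{2\theta_q-\eps}
\]
for all large $T$ and all $1/T\leq\delta\leq1/\log T$. For odd $q$ we even have
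\[
 \frac1T\int_T^{2T}|R_\delta(t)|\,dt\gg\delta\,T^{\theta_q-\eps}.
\]
In particular, $R(t)=\Omega(t^{\theta_q-\eps})$ for each of the seven values of $q$.
\end{thm}

Thus Conjecture~\ref{conj} fails by a power of $T$ as soon as $\delta\geq T^{-\theta_q+\eps}$. For $q=5$ this means windows containing at least $T^{3/4+\eps}$ levels. In this case the responsible oscillation has a simple description.

\begin{thm}\label{golden}
Let $\lambda=(1+\sqrt5)/2$, and let $t_j>0$ run through the parameters of the odd Maass cusp forms for $\Gamma_5$. Fix $\eps>0$ and a real $w\in C_c^\infty((1,2))$. As $T\to\infty$, uniformly for integers $n$ with $T^{1/4+\eps}\leq\lambda^n\leq T^{1/2-\eps}$,
\begin{multline*}
 \sum_j w\Big(\frac{t_j}T\Big)\cos\Big(2t_j\log\frac{5t_j}{\pi e\lambda^n}-\frac\pi4\Big)\\
 =\Big((-1)^n\frac{5\sqrt5}{48\pi^{3/2}}\int\sqrt x\,w(x)\,dx+o(1)\Big)\frac{T^{3/2}}{\lambda^n}.
\end{multline*}
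\end{thm}

The phenomenon is not tied to cusps or to reflections. In Section~\ref{sec_modular} we recall the notion of a modular embedding over a totally real field $K$. It assigns a Lyapunov exponent $\kappa_\sigma\in[0,1]$ to each embedding $\sigma\neq\id$ of $K$. Let $\Lambda=\sum_{\sigma\neq\id}\kappa_\sigma$.

\begin{thm}\label{general}
Let $\Gamma\leq\PSL_2(\R)$ be a lattice with a modular embedding over $K$ such that $\Lambda<1$, and let $\eps>0$.
\begin{enumerate}[{\rm (i)}]
\item For all large $T$ and all $1/T\leq\delta\leq1/\log T$,
\[
 \frac1T\int_T^{2T}|R_\delta(t)|\,dt\gg\delta\,T^{\theta(\Lambda)-\eps}.
\]
\item Fix $w\in C_c^\infty((1,2))$. As $T\to\infty$, uniformly for algebraic integers $\xi\in K$ with $0<\xi\leq T^{1/2-\eps}$ and $|\sigma\xi|\leq(\xi/T)^{\kappa_\sigma+\eps}$ for all $\sigma\neq\id$,
\begin{multline*}
 \int w\Big(\frac tT\Big)\exp\Big(2it\log\frac t{\pi e\xi}\Big)\,dN(t)\\
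 =\Big(\frac{e^{i\pi/4}}{\pi^{3/2}}\int\sqrt x\,w(x)\,dx+o(1)\Big)\frac{T^{3/2}}\xi .
\end{multline*}
\end{enumerate}
\end{thm}

For example, every closed surface uniformized by a subgroup of the nonarithmetic $(2,3,13)$ triangle group satisfies $R(t)=\Omega(t^{3/8-\eps})$. Theorem~\ref{general} also covers a finite index subgroup of each nonarithmetic group treated in \cite{BCDT}, and hence infinitely many commensurability classes. As far as we know, these are the first polynomial lower bounds for $R$ or $V$ on nonarithmetic hyperbolic surfaces.

The idea of converting sparse traces into spectral fluctuations is Selberg's, and the use of modular embeddings to control conjugate traces is from \cite{BCDT}. The sums in Theorems~\ref{golden} and~\ref{general} resemble those studied by Fujii \cite{Fu} for the Riemann zeros. Our proofs use the typical size of the conjugate traces instead of their maximal size, which gives the explicit exponents. They also use test functions that are almost constant on the typical lengths, which gives asymptotic formulas and bounds for every large $T$. For the odd spectrum the main term of this argument cancels, and we recover one from a bias of the traces in residue classes.

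Sections~\ref{prelims} and~\ref{sec_modular} contain the background and the estimate for conjugate traces. In Section~\ref{sec_strategy} we explain the strategy and prove Theorem~\ref{general}. Odd $q$ are treated in Section~\ref{sec_odd}, and even $q$ in Section~\ref{sec_even}. Section~\ref{sec_remarks} discusses what remains open.

We write $\mathbf e(x)=e^{2\pi ix}$ and $\wh g(t)=\int g(u)e^{itu}\,du$. Implied constants may depend on the group and on fixed data such as $\eps$, $\eta$ and $w$, but not on $T$ or $\delta$.

\section{Preliminaries on Hecke triangle groups, the trace formula and closed geodesics}\label{prelims}

We represent elements of $\PGL_2(\R)$ by matrices of determinant $\pm1$. Those of determinant $-1$ act antiholomorphically on the upper half-plane $\h$. Let
\[
 Q=\bmat0110,\qquad J=\bmat{-1}001,\qquad J'=\bmat{-1}\lambda01 .
\]
These are the reflections in the sides of the triangle $\{|z|\geq1,\ 0\leq\Rea z\leq\lambda/2\}$, whose angles are $\pi/2$, $\pi/q$ and $0$. They generate a group $\wt\Gamma_q$ that contains $\Gamma_q$ with index two. Odd and even functions on $\Gamma_q\backslash\h$ correspond to the Dirichlet and the Neumann problem on this triangle.

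For $\gamma\in\PGL_2(\R)$ let $\ell(\gamma)=\lim_n d(z,\gamma^nz)/n$. The spectral radius of $\gamma$ is $e^{\ell(\gamma)/2}$. We call $\gamma$ hyperbolic if $\ell(\gamma)>0$, which includes glide reflections. In this case
\begin{equation}\label{trlength}
 |\tr\gamma|=e^{\ell(\gamma)/2}+\det\gamma\cdot e^{-\ell(\gamma)/2}.
\end{equation}
For a lattice $\Delta\leq\PGL_2(\R)$, sums over $[\gamma]$ run through its hyperbolic conjugacy classes, and $\ell_0(\gamma)$ is the primitive period of the corresponding orbit of the geodesic flow. Only finitely many closed geodesics lie on mirrors of $\Delta$. They account for $O(x)$ classes of length at most $x$, and these classes are absorbed in all error terms below.

\subsection*{Counting functions}
For a lattice $\Gamma\leq\PSL_2(\R)$ with scattering determinant $\varphi$, let
\[
 N_\Gamma(t)=\#\{j: 0<t_j\leq t\}-\frac1{4\pi}\int_{-t}^t\frac{\varphi'}{\varphi}\Big(\frac12+ir\Big)\,dr .
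\]
The integral is absent if $\Gamma$ is cocompact. Let $N_q^-$ count the odd Maass cusp forms for $\Gamma_q$, and let $N_q^+=N_{\Gamma_q}-N_q^-$ be the counting function of the even spectrum. We treat three cases at the same time:
\begin{align*}
 N&=N_\Gamma, & \Delta&=\Gamma, & \chi&=1;\\
 N&=N_q^+, & \Delta&=\wt\Gamma_q, & \chi&=1;\\
 N&=N_q^-, & \Delta&=\wt\Gamma_q, & \chi&=\det .
\end{align*}
In each case the variation of $N$ on $[0,t]$ is $O(1+t^2)$, see \cite[Chapters 10 and 11]{Iw}. The Weyl law has a main term of the form $\overline N(t)=c_2t^2+c_1t\log t+c_0t$, and we set $R=N-\overline N$ on $[1,\infty)$. The values of the $c_i$ play no role in our proofs.

\subsection*{The trace formula}
For $g\in C_c^\infty((1,\infty))$ put
\[
 \mc P(g)=\sum_{[\gamma]}a(\gamma)g(\ell(\gamma)),\qquad a(\gamma)=\frac{\chi(\gamma)\,\ell_0(\gamma)}{e^{\ell(\gamma)/2}-\det\gamma\cdot e^{-\ell(\gamma)/2}}.
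\]

\begin{thm}[Selberg, Venkov]\label{traceformula}
Let $g\in C_c^\infty((1,\infty))$ and $h(t)=\wh g(t)+\wh g(-t)$. Then
\[
 \int_{(0,\infty)}h\,dN+\sum_{t_j\in i[0,1/2]}h(t_j)=\mc P(g)+O\big(\|g\|_1+\|g\|_\infty\big),
\]
where the finite sum runs over the eigenvalues at most $\frac14$ of the problem under consideration.
\end{thm}

For $N_\Gamma$ this is \cite[Theorem 10.2]{Iw}. For $N_q^-$ it is the trace formula for the Dirichlet problem \cite[Section 6.5]{Ve}, and the case $N_q^+$ follows by subtraction. The weights $a(\gamma)$ for $N_q^\pm$ are also the coefficients in the logarithmic derivatives of the two determinants in \cite{Po}. Since $g$ vanishes on $[0,1]$, each non-hyperbolic term of these formulas is an integral of $g$ against a bounded function. The classes on mirrors contribute $O(\|g\|_\infty)$.

\subsection*{Closed geodesics}
Let $G_t$ be the geodesic flow on $\Delta\backslash S\h$, let $\mu$ be the Liouville probability measure, and let $v_\gamma$ be a vector on the periodic orbit of $[\gamma]$.

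\begin{thm}[{see \cite[Chapter 5]{Ro}}]\label{equi}
For every lattice $\Delta\leq\PGL_2(\R)$ and every bounded continuous function $f$ on $\Delta\backslash S\h$ we have, as $x\to\infty$,
\[
 \sum_{[\gamma]:\,\ell(\gamma)\leq x}\ \int_0^{\ell_0(\gamma)}f(G_tv_\gamma)\,dt=\Big(\int f\,d\mu+o(1)\Big)e^x .
\]
\end{thm}

We need the following case of the Chebotarev theorem. We call a function $F$ on a finite group \textit{rational} if $F(b)=F(b')$ whenever $b$ and $b'$ generate conjugate subgroups.

\begin{lemma}\label{cheb}
Let $\gamma\mapsto\overline\gamma$ be a homomorphism of $\Delta$ onto a finite group $G$. Let $F$ be a rational function on $G$ with mean value $M$, and let $W\in C_c^\infty((1,2))$. Then, as $Y\to\infty$,
\[
 \sum_{[\gamma]}|a(\gamma)|\,F(\overline\gamma)\,W\big(e^{\ell(\gamma)/2}/Y\big)=\Big(2M\int W(x)\,dx+o(1)\Big)Y .
\]
\end{lemma}

\begin{proof}
By Artin's induction theorem \cite[Section 13.1]{Se} we may assume that $F(b)$ is the number of fixed points of $b$ on $G/C$ for some subgroup $C$. Then $M=1$. Let $\Delta_C\leq\Delta$ be the preimage of $C$. The lifts of the orbit of $[\gamma]$ to $\Delta_C\backslash S\h$ that close up at time $\ell(\gamma)$ have total primitive period $\ell_0(\gamma)F(\overline\gamma)$. Hence Theorem~\ref{equi} for $\Delta_C$ and $f=1$ gives $\sum_{\ell(\gamma)\leq x}\ell_0(\gamma)F(\overline\gamma)\sim e^x$. Since $|a(\gamma)|\sim\ell_0(\gamma)e^{-\ell(\gamma)/2}$, the claim follows by partial summation.
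\end{proof}

\section{Modular embeddings, Lyapunov exponents, and traces}\label{sec_modular}

Let $K\subset\R$ be a totally real number field with ring of integers $\mc O$, and let $\Delta\leq\PGL_2(\R)$ be a lattice whose traces lie in $\mc O$. Following \cite{CW,SW}, we say that $\Delta$ has a \textit{modular embedding over $K$} if each embedding $\sigma\neq\id$ of $K$ satisfies one of the following conditions.
\begin{itemize}
\item The set $\sigma(\tr\Delta)$ is bounded. We put $\kappa_\sigma=0$.
\item There are a homomorphism $\rho\colon\Delta\to\PGL_2(\R)$ with $|\tr\rho(\gamma)|=|\sigma(\tr\gamma)|$ and a holomorphic map $\Phi\colon\h\to\h$ with $\Phi(\gamma z)=\rho(\gamma)\Phi(z)$. We let $\kappa_\sigma$ be the mean value over $\Delta\backslash\h$ of the hyperbolic Jacobian
\[
 \mc J(z)=|\Phi'(z)|^2\,(\Ima z)^2/(\Ima\Phi(z))^2 .
\]
\end{itemize}
By the Schwarz--Pick lemma $\Phi$ is $1$-Lipschitz and $\kappa_\sigma\leq1$. The modular embedding and the numbers $\kappa_\sigma$ pass to subgroups of finite index.

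\subsection{Examples}\label{examples}
Let $1\leq j<q/2$ be coprime to $q$. Replacing $\lambda$ by $2\cos(j\pi/q)$ in $Q,J,J'$ gives the reflections in a triangle with angles $\pi/2$, $j\pi/q$, $0$. This defines a homomorphism $\rho_j$ on $\wt\Gamma_q$. By Schwarz reflection, the conformal map between the two triangles extends to a $\rho_j$-equivariant holomorphic map $\h\to\h$ \cite{CW}. Its mean Jacobian is the ratio of the two areas, that is,
\[
 \kappa_j=\frac{q-2j}{q-2}.
\]
Every embedding of $K=\Q(\lambda)$ satisfies $\sigma(\lambda)=\pm2\cos(j\pi/q)$ for one such $j$, and changing the sign amounts to conjugation by $J$. So $\wt\Gamma_q$ has a modular embedding over $K$. For odd $q$ each $j$ occurs once, and $\Lambda=\Lambda_q$. For even $q$ each $j$ occurs twice, and the $j$ correspond to the embeddings of $\Q(\lambda^2)$.

The $(2,3,13)$ triangle group has traces in $\Z[2\cos(\pi/13)]$. Its conjugates belong to the angles $\pi/2$, $\pi/3$, $j\pi/13$ with $1\leq j\leq6$. For $j\geq3$ these triangles are spherical and the traces are bounded. For $j=2$ the area ratio is $1/7$. Hence $\Lambda=1/7$ and $\theta(\Lambda)=3/8$.

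Finally, let $\Gamma$ be semi-arithmetic of arithmetic dimension two with a modular embedding, as in \cite{BCDT}. The subgroup generated by squares has a modular embedding over the invariant trace field $K$, with a single unbounded $\sigma\neq\id$. If $\Phi$ were an isometry, then $\sigma$ would fix all squares of traces, and these generate $K$. Therefore $\mc J<1$ and $\Lambda<1$. This class includes McMullen's infinite family of Veech groups \cite{Mc}.

\subsection{Typical conjugate traces}
Fix $C_0\geq2$ such that $|\sigma(\tr\gamma)|\leq C_0$ for all bounded $\sigma$. For $\eta>0$ we call a hyperbolic class $[\gamma]$ \textit{$\eta$-good} if
\[
 |\sigma(\tr\gamma)|\leq C_0\,e^{(\kappa_\sigma+\eta)\ell(\gamma)/2}\qquad\text{for all }\sigma\neq\id ,
\]
and \textit{$\eta$-bad} otherwise. The proof of the next statement contains the known description of Lyapunov exponents as area ratios, compare \cite{BM}.

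\begin{prop}\label{good}
Let $\eta>0$ and $Y=e^{L/2}$. The sum of $|a(\gamma)|$ over all classes with $L\leq\ell(\gamma)\leq L+2$ is $O(Y)$. The sum over the $\eta$-bad ones is $o(Y)$ as $L\to\infty$.
\end{prop}

\begin{proof}
The first claim is immediate from Theorem~\ref{equi}. For the second it suffices to treat one $\sigma$ with data $\rho$, $\Phi$ and $\kappa=\kappa_\sigma$. Let $v(t)$ denote the base point of $G_tv$, and put
\[
 D_r(v)=d\big(\Phi(v(0)),\Phi(v(r))\big).
\]
This function is continuous and $\Delta$-invariant, and it satisfies $0\leq D_r\leq r$ and $D_{r+r'}\leq D_r+D_{r'}\circ G_r$.

Let $\Psi(r)=2\log\cosh(r/2)$. Since $\Psi''+\coth(r)\Psi'=1$, the function $z\mapsto\Psi(d(z_0,z))$ has hyperbolic Laplacian $1$. As $\Phi$ is holomorphic, the function $z\mapsto\Psi(d(\Phi(x),\Phi(z)))$ has Laplacian $\mc J$. By Green's formula, its mean over the circle of radius $r$ about $x$ has $r$-derivative
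\[
 \frac1{2\pi\sinh r}\int_{B(x,r)}\mc J .
\]
Because $\mu$ is invariant under the flow, the average of this expression over $x\in\Delta\backslash\h$ is $\kappa(\cosh r-1)/\sinh r=\kappa\Psi'(r)$. Hence
\[
 \int\Psi(D_r)\,d\mu=\kappa\,\Psi(r).
\]
Since $\Psi(r)=r+O(1)$, we obtain $\int D_r\,d\mu=\kappa r+O(1)$. The map $G_1$ is ergodic, so Kingman's theorem shows that $f_n=|D_n/n-\kappa|$ tends to $0$ in $L^1(\mu)$.

On the orbit of $[\gamma]$, the quotient $D_r/r$ tends to $\ell(\rho(\gamma))/\ell(\gamma)$ as $r\to\infty$. By subadditivity this limit is at most the average of $D_n/n$ over the orbit, for every $n$. Suppose that $[\gamma]$ violates the inequality for $\sigma$. Then $\ell(\rho(\gamma))>(\kappa+\eta)\ell(\gamma)$, because $|\tr\rho(\gamma)|\leq2e^{\ell(\rho(\gamma))/2}$. So the average of $f_n$ over the orbit exceeds $\eta$. By Theorem~\ref{equi}, the sum of $\ell_0(\gamma)$ over these classes with $\ell(\gamma)\leq x$ is at most
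\[
 \eta^{-1}\big(\|f_n\|_1+o(1)\big)e^x .
\]
As $n$ is arbitrary, it is $o(e^x)$.
\end{proof}

\section{Strategy of the proofs, and proof of Theorem~\ref{general}}\label{sec_strategy}

Let $Y=e^{L/2}$. The weights $|a(\gamma)|$ on $[L,L+2]$ have total mass of order $Y$. We look for a bounded function $g$ that oscillates at frequency $T$, but for which $\mc P(g)$ is still of order $Y$. Such a function exists once $T$ is somewhat larger than $Y^{1+\Lambda}$, because the good traces then lie close to an arithmetic progression. The trace formula turns this into a correlation between $\wh g$ and $R_\delta$.

\subsection*{Localized test functions}
Consider a family $g=g_T\in C_c^\infty((L,L+2))$ with $1\leq L\leq2\log T$ and $\|g\|_\infty\ll1$. We call it \textit{localized} if for every $A$ there is $k$ such that
\[
 |\wh{fg}(t)|\ll_A\|f\|_{C^k}\,(T+|t|)^{-A}\qquad\text{for } t\in\R\setminus[T,2T]
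\]
and all smooth $f$ on $[L,L+2]$. For $1/T\leq\delta\leq1/\log T$ put
\[
 m_\delta(u)=\frac{i\delta u}{1-e^{-i\delta u}}.
\]
For large $T$ we have $\delta u\leq3$ on $[L,L+2]$. Hence $m_\delta$ and each of its derivatives are uniformly bounded there.

\begin{lemma}\label{transfer}
If $g$ is localized, then
\begin{align}
 \int_T^{2T}\wh g\,dN&=\mc P(g)+O(1),\label{tr1}\\
 \int_T^{2T}\wh{m_\delta g}(t)\,R_\delta(t)\,dt&=\delta\big(\mc P(g)+O(1)\big).\label{tr2}
\end{align}
\end{lemma}

\begin{proof}
We apply Theorem~\ref{traceformula}. For $t_j\in i[0,1/2]$ the function $f(u)=e^{\pm it_ju}$ has $C^k$-norm $O(T)$. Localization at $t=0$ therefore gives $h(t_j)=O(1)$. Since the variation of $N$ grows polynomially, the term $\wh g(-t)$ and the range outside $[T,2T]$ also contribute $O(1)$. This proves \eqref{tr1}.

Let $\omega\in C_c^\infty((\frac12,3))$ be equal to $1$ on $[1,2]$. Repeated integration by parts shows that the Fourier transform of $\omega(t/T)\overline N{}'(t)$ is $O(1)$ on $[1,\infty)$. Hence $\int_1^\infty\wh g\,d\overline N=O(1)$. Extending $R$ by a constant to $t\leq1$, we get $\int\wh g\,dR=\mc P(g)+O(1)$. By the choice of $m_\delta$ we have $\int_{x-\delta}^x\wh{m_\delta g}(t)\,dt=\delta\,\wh g(x)$. Fubini's theorem now yields
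\[
 \int_\R\wh{m_\delta g}(t)R_\delta(t)\,dt=\delta\int\wh g\,dR .
\]
As $R_\delta(t)\ll1+t^2$, the range outside $[T,2T]$ contributes $O(1/T)=O(\delta)$.
\end{proof}

\subsection*{Oscillations that the traces do not see}
Fix $\eta,c>0$ and $W\in C_c^\infty((1,2))$. Let $\xi\in K$ and $Y\asymp T/\xi$ satisfy
\begin{equation}\label{setup}
\begin{gathered}
 1\leq\xi\ll T^{1/2-\eta},\qquad |\sigma\xi|\ll Y^{-\kappa_\sigma-\eta}\quad(\sigma\neq\id),\\
 \pi\xi Y\cdot\supp W\subseteq[(1+c)T,(2-c)T].
\end{gathered}
\end{equation}
We put $L=2\log Y$ and
\[
 g_\xi(u)=W(e^{u/2}/Y)\,\mathbf e(-\xi e^{u/2}).
\]
The trace from $K$ to $\Q$ is denoted by $\Tr$.

\begin{lemma}\label{chirp}
Assume \eqref{setup}. Then $g_\xi$ is localized, $\|\wh{m_\delta g_\xi}\|_\infty\ll T^{-1/2}$, and
\begin{equation}\label{geom}
 \mc P(g_\xi)=\sum_{[\gamma]}a(\gamma)\,W\big(e^{\ell(\gamma)/2}/Y\big)\,\mathbf e\big(-\Tr(\xi|\tr\gamma|)\big)+o(Y).
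\end{equation}
If moreover $Y=T/(\pi\xi)$ and $W(x)=\sqrt x\,w(x)$, then
\begin{equation}\label{spec}
 \int w\Big(\frac tT\Big)\exp\Big(2it\log\frac t{\pi e\xi}\Big)\,dN(t)=e^{i\pi/4}\Big(\frac T{4\pi}\Big)^{1/2}\mc P(g_\xi)+O(T).
\end{equation}
\end{lemma}

\begin{proof}
The phase in the integral $\wh{fg_\xi}(t)$ is $\phi(u)=tu-2\pi\xi e^{u/2}$. On the support of $g_\xi$ all derivatives of $\phi$ of order at least two have size $\asymp T$. For $t\notin[T,2T]$ we have $|\phi'|=|t-\pi\xi e^{u/2}|\gg T+|t|$ there. Integration by parts gives the localization, and van der Corput's second derivative test gives the bound $T^{-1/2}$.

Let $[\gamma]$ be $\frac\eta2$-good with $e^{\ell(\gamma)/2}\asymp Y$, and let $\tau=|\tr\gamma|\in\mc O$. By \eqref{trlength},
\[
 \xi e^{\ell(\gamma)/2}=\Tr(\xi\tau)-\sum_{\sigma\neq\id}\sigma(\xi)\sigma(\tau)+O(\xi/Y)=\Tr(\xi\tau)+O\big(Y^{-\eta/2}+T^{-2\eta}\big).
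\]
Together with Proposition~\ref{good} this proves \eqref{geom}.

Now let $Y=T/(\pi\xi)$ and $t\in[T,2T]$. With $u=L+v$ the phase becomes $tL+T(vt/T-2e^{v/2})$, and the amplitude $W(e^{v/2})$ is fixed. At the only stationary point we have $e^{v/2}=t/T$, $\phi=2t\log(t/\pi e\xi)$ and $\phi''=-t/2$. The method of stationary phase gives, uniformly in $t$,
\[
 \wh g_\xi(t)=e^{-i\pi/4}\Big(\frac{4\pi}T\Big)^{1/2}w\Big(\frac tT\Big)\exp\Big(2it\log\frac t{\pi e\xi}\Big)+O(T^{-3/2}).
\]
We insert this into \eqref{tr1}. The variation of $N$ on $[T,2T]$ is $O(T^2)$, so \eqref{spec} follows.
\end{proof}

\subsection*{Choice of the frequency}
Suppose that $\Lambda<1$, and let $d=[K:\Q]$. For small $\eta>0$ put
\[
 X=T^{1/(1+\Lambda+(d-1)\eta)}.
\]
By Dirichlet's unit theorem there is a positive unit $\beta\in\mc O$ with
\begin{equation}\label{unit}
 |\sigma\beta|\asymp X^{-\kappa_\sigma-\eta}\quad(\sigma\neq\id),\qquad\text{and hence}\qquad\beta\asymp T/X .
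\end{equation}
If $\eta$ is small enough, then $\beta\ll T^{1/2-\eta}$. Also $\beta\geq1$ for large $T$. Since $1/(1+\Lambda)-1/2=\theta(\Lambda)$, we have
\begin{equation}\label{exponent}
 XT^{-1/2}\geq T^{\theta(\Lambda)-\eps}\qquad\text{if $\eta$ is small in terms of $\eps$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $\xi\in\mc O$ and $Y=T/(\pi\xi)$ satisfy \eqref{setup}. Then $\Tr(\xi|\tr\gamma|)\in\Z$. By \eqref{geom} and Lemma~\ref{cheb} with the trivial group,
\begin{equation}\label{mainterm}
 \mc P(g_\xi)=\Big(2\int W(x)\,dx+o(1)\Big)Y .
\end{equation}
In the situation of (ii) we have $\xi\geq1$, because the norm of $\xi$ is a nonzero integer. So \eqref{setup} holds with $\eta=\eps$. We insert \eqref{mainterm} into \eqref{spec} and note that $T=o(T^{3/2}/\xi)$. This proves (ii).

For (i) we take $\xi=\beta$ and a nonzero $W\geq0$. Then $Y\asymp X$. From \eqref{tr2}, \eqref{mainterm} and Lemma~\ref{chirp} we get
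\[
 \delta X\ll T^{-1/2}\int_T^{2T}|R_\delta(t)|\,dt ,
\]
and \eqref{exponent} completes the proof.
\end{proof}

\section{Hecke triangle groups with $q$ odd}\label{sec_odd}

Let $q\in\{5,7,9\}$, $K=\Q(\lambda)$ and $\Delta=\wt\Gamma_q$, so that $\Lambda=\Lambda_q<1$. For the odd spectrum the preceding argument gives nothing: the glide reflections carry the weight $\chi=-1$ and cancel the main term in \eqref{mainterm}. However, the traces of the two kinds of elements are distributed differently in residue classes.

\subsection{Traces modulo a prime}
Let $\mf p$ be a prime ideal of $\mc O$ with residue field $\F_p$, where $p$ is an odd prime number. Reduction modulo $\mf p$ maps $\wt\Gamma_q$ to
\[
 G=\{b\in\GL_2(\F_p):\det b=\pm1\}/\{\pm1\}.
\]
This map is onto. Indeed, $\lambda$ is a unit for odd $q$, so the upper and lower unipotent matrices with off-diagonal entry $\lambda$ generate $\SL_2(\F_p)$, and $\det Q=-1$. The number of matrices in $\GL_2(\F_p)$ with trace $\tau$ and determinant $\nu$ is
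\begin{equation}\label{count}
 p^2+p\Big(\frac{\tau^2-4\nu}p\Big),
\end{equation}
and exactly $2p(p^2-1)$ matrices have determinant $\pm1$.

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{main} for odd $q$]
Choose a prime $p\equiv-1\pmod{4q}$. It splits completely in $K$. Let $\mf p$ be a prime above $p$. Define $F(b)=\chi(b)$ if $\tr b=0$, and $F(b)=0$ otherwise. Elements of trace zero have order two in $G$, so $F$ is rational. Since $p\equiv3\pmod4$, formula \eqref{count} gives $p^2-p$ matrices of trace zero with determinant $1$, and $p^2+p$ with determinant $-1$. The mean value of $F$ is therefore
\[
 M=\frac p{p^2-1}\quad\text{if }\chi=1,\qquad M=-\frac1{p^2-1}\quad\text{if }\chi=\det .
\]
In both cases $M\neq0$.

Let $\mf d$ be the different of $K$, and fix a positive $\xi_0\in\mf p^{-1}\mf d^{-1}\setminus\mf d^{-1}$. Let $\beta$ be as in \eqref{unit}, and put $\xi=\xi_0\beta$. Then $\tau\mapsto\mathbf e(\Tr(\xi\tau))$ is a nontrivial character of $\mc O/\mf p$. Fix a nonzero $W\geq0$ supported in $[1.2,1.5]$, and put $Y=T/(10p\pi\xi)\asymp X$. Each of the numbers $k\xi$ with $10p\leq k<11p$ satisfies \eqref{setup} with this $Y$. Let
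\[
 g=\frac1p\sum_{k=10p}^{11p-1}g_{k\xi}.
\]
The average of $\mathbf e(-k\Tr(\xi\tau))$ over these $k$ is $1$ for $\tau\in\mf p$ and $0$ for all other $\tau\in\mc O$. Thus \eqref{geom} and Lemma~\ref{cheb} yield
\[
 \mc P(g)=\sum_{[\gamma]}|a(\gamma)|F(\overline\gamma)W\big(e^{\ell(\gamma)/2}/Y\big)+o(Y)=\Big(2M\int W(x)\,dx+o(1)\Big)Y .
\]
By Lemma~\ref{chirp} the function $g$ is localized and $\|\wh{m_\delta g}\|_\infty\ll T^{-1/2}$. Now \eqref{tr2} and \eqref{exponent} give
\[
 \frac1T\int_T^{2T}|R_\delta(t)|\,dt\gg\delta XT^{-1/2}\geq\delta\,T^{\theta_q-\eps}.
\]
The bound for $V$ follows from the Cauchy--Schwarz inequality. The choice $\delta=1/\log T$ gives the bound for $R$.
\end{proof}

\subsection{The golden ratio}

\begin{proof}[Proof of Theorem~\ref{golden}]
Here $\mc O=\Z[\lambda]$, and the nontrivial embedding has $\kappa_\sigma=1/3$ and $|\sigma\lambda|=\lambda^{-1}$. We take $\chi=\det$, $\mf p=(\sqrt5)$, $\xi=\lambda^n/5$, $Y=T/(\pi\xi)$ and $W(x)=\sqrt x\,w(x)$. Since $\lambda^n\geq T^{1/4+\eps}$, we have $Y^{1/3}\ll T^{1/4}$. So \eqref{setup} holds for some $\eta>0$ depending only on $\eps$.

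Modulo $\mf p$ we have $\lambda\equiv3$ and $\Tr x\equiv2x$ for $x\in\mc O$. Hence, with $k=2\cdot3^n$,
\[
 \det\gamma\cdot\Rea\mathbf e\big(-\Tr(\xi|\tr\gamma|)\big)=F(\overline\gamma),\qquad F(b)=\det b\cdot\cos\frac{2\pi k\tr b}5 .
\]
The function $F$ is rational. Indeed, $G$ is the direct product of $\PSL_2(\F_5)$ and the group of order two generated by the scalar matrix $2$. In $\PSL_2(\F_5)$ the order of an element determines its trace up to sign: the orders $1$ and $5$ give $\pm2$, the order $2$ gives $0$, and the order $3$ gives $\pm1$.

By \eqref{count}, the numbers of matrices with trace $0$, $1$, $2$ are $30$, $20$, $25$ for determinant $1$, and $30$, $25$, $20$ for determinant $-1$. The counts for $\tau$ and $-\tau$ agree. So the mean value of $F$ is
\[
 M=\frac{10}{240}\Big(\cos\frac{4\pi k}5-\cos\frac{2\pi k}5\Big)=-\Big(\frac k5\Big)\frac{\sqrt5}{48}=(-1)^n\frac{\sqrt5}{48}.
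\]
By \eqref{geom} and Lemma~\ref{cheb} we have $\Rea\mc P(g_\xi)=(2M\int W+o(1))Y$. We multiply \eqref{spec} by $e^{-i\pi/4}$, take real parts and insert $Y=5T/(\pi\lambda^n)$. This gives the claimed formula.
\end{proof}

\section{Hecke triangle groups with $q$ even}\label{sec_even}

Let $q\in\{8,10,12,18\}$, $K=\Q(\lambda)$ and $\Delta=\wt\Gamma_q$. Put $\mf o=\Z[\lambda^2]$ and $d=[\Q(\lambda^2):\Q]$. Matrices of the two shapes
\[
 \bmat{*}{*\lambda}{*\lambda}{*},\qquad\bmat{*\lambda}{*}{*}{*\lambda}\qquad(*\in\mf o)
\]
are closed under multiplication and include $Q$, $J$ and $J'$. So each trace lies in $\mf o$ or in $\lambda\mf o$. These two kinds of traces interfere at the frequency used in Section~\ref{sec_odd}. We therefore pass to a higher frequency, at which all good lengths can be told apart.

Fix a small $\eta>0$, and let ``good'' mean $\eta$-good. As before, $Y=e^{L/2}$.

\subsection{Separation of lengths}

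\begin{lemma}\label{sep}
For large $L$ the following holds.
\begin{enumerate}[{\rm (i)}]
\item Distinct lengths of good classes in $[L,L+2]$ differ by $\gg Y^{-2-2\Lambda_q-2d\eta}$.
\item There is a set $\mc E\subseteq[L+\frac12,L+\frac32]$ of lengths of good classes such that
\[
 \#\mc E\ll Y^{1+\Lambda_q+d\eta}\qquad\text{and}\qquad\sum_{[\gamma]\text{ good},\ \ell(\gamma)\in\mc E}a(\gamma)\gg Y .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{trlength}, the number $2\cosh\ell(\gamma)=(\tr\gamma)^2-2\det\gamma$ lies in $\mf o$. For a good class with length in $[L,L+2]$, its conjugate with index $j>1$ is $O(Y^{2\kappa_j+2\eta})$, in the notation of Section~\ref{examples}. A nonzero element of $\mf o$ has norm at least $1$ in absolute value. Hence distinct values of $2\cosh\ell(\gamma)$ differ by $\gg Y^{-2\Lambda_q-2d\eta}$. The derivative of $2\cosh$ on $[L,L+2]$ is $\asymp Y^2$, which proves (i).

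Let $\mc E_0$ be the set of lengths in $[L+\frac12,L+\frac32]$ of good classes with determinant $1$. For each of them $|\tr\gamma|$ or $\lambda|\tr\gamma|$ is an element of $\mf o$ of size $O(Y)$, with conjugates $O(Y^{\kappa_j+\eta})$. By the same norm argument such elements are spaced by $\gg Y^{-\Lambda_q-d\eta}$. Thus $\#\mc E_0\ll Y^{1+\Lambda_q+d\eta}$. Classes of determinant $1$ have $a(\gamma)>0$ for both choices of $\chi$. By Lemma~\ref{cheb}, applied to $\det$, and by Proposition~\ref{good}, the good ones with length in $\mc E_0$ have total weight $\gg Y$.

We obtain $\mc E$ from $\mc E_0$ by deleting every length that also belongs to a good class of determinant $-1$. It remains to show that this costs only $o(Y)$. For such a length, the two absolute traces satisfy $\tau^2-\tau'^2=4$ by \eqref{trlength}. Then $\alpha=\tau+\tau'$ divides $4$ in $\mc O$, and all conjugates of $\alpha$ are $O(Y^2)$. Up to units $4$ has finitely many divisors, so the unit theorem leaves $O(L^{2d})$ possibilities for $\alpha$. Since $2\tau=\alpha+4/\alpha$, at most $O(L^{2d})$ lengths are deleted.

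The prime geodesic theorem for $\Gamma_q$ has a continuous main term and an error $O(e^{3x/4})$ at length $x$ \cite[Theorem 10.5]{Iw}. So the classes of determinant $1$ with any one length in $[L,L+2]$ have total weight $O(Y^{1/2})$. The deleted weight is therefore $O(L^{2d}Y^{1/2})=o(Y)$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{main} for even $q$]
Define $H$ and $Y$ by
\[
 H=T^{1-\eta}=Y^{2+2\Lambda_q+3d\eta}.
\]
Fix $\psi\in C_c^\infty((-1,1))$ with $0\leq\psi\leq1$ and $\psi(0)=1$, and put
\[
 g(u)=\sum_{l\in\mc E}\psi\big(H(u-l)\big)\,e^{-3iT(u-l)/2}.
\]
By Lemma~\ref{sep}(i), for large $T$ the summands have disjoint supports, and each support contains exactly one length of a good class. Hence
\[
 \|g\|_\infty\leq1,\qquad\|g\|_2^2\ll\#\mc E/H,
\]
and on lengths of good classes $g$ agrees with the indicator function of $\mc E$. Lemma~\ref{sep}(ii) and Proposition~\ref{good} now give $|\mc P(g)|\gg Y$.

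For $t\notin[T,2T]$ we have $|t-3T/2|\gg T+|t|$. Integrating by parts $k$ times, we find
\[
 |\wh{fg}(t)|\ll_k\|f\|_{C^k}\Big(\frac H{T+|t|}\Big)^k\leq\|f\|_{C^k}(T+|t|)^{-\eta k}.
\]
So $g$ is localized. From \eqref{tr2}, the Cauchy--Schwarz inequality and Plancherel's theorem we get
\[
 \delta^2Y^2\ll\|m_\delta g\|_2^2\int_T^{2T}R_\delta(t)^2\,dt\ll\frac{\#\mc E}H\,T\,V(T,\delta).
\]
Therefore
\[
 V(T,\delta)\gg\delta^2\,T^{-\eta}\,Y^{1-\Lambda_q-d\eta}.
\]
As $\eta\to0$, the exponent of $T$ on the right tends to $(1-\Lambda_q)/(2+2\Lambda_q)=2\theta_q$. This proves the bound for $V$, and $\delta=1/\log T$ again gives the bound for $R$.
\end{proof}

\section{Concluding remarks}\label{sec_remarks}

Our results concern windows that contain a power of $T$ many levels. They do not contradict GOE statistics at the scale of the mean spacing, which the numerical evidence in \cite{BGGS} supports for nonarithmetic Hecke triangle groups. Nor do they contradict Berry's prediction for generic surfaces. They show that being nonarithmetic does not suffice for this prediction to hold.

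The function $N_q^+$ counts even cusp forms and the winding of the scattering determinant together, and our method does not separate the two. If the Phillips--Sarnak conjecture is true for one of the seven groups, then Theorem~\ref{main} shows that the phase of its scattering determinant has fluctuations of size $\Omega(t^{\theta_q-\eps})$.

We do not claim that the exponents are optimal. Geodesics with atypically small conjugate traces may increase them, and the loss of a factor $2$ for even $q$ comes from the method. We prove nothing for $\Lambda_q\geq1$. The groups $\Gamma_{14}$ and $\Gamma_{30}$, for which $\Lambda_q=1$, are the natural next cases. It remains open whether Conjecture~\ref{conj} holds for all large $q$.

\end{document}
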